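\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\on}{s}
\newcommand{\of}{\bar{s}}
\newcommand{\ED}{\textsf{ED}}
\newcommand{\LCS}{\textsf{LCS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rt}{\mathrm{root}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\lcs}{lcs}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\boxedtext}[1]{\begin{center}\fbox{\parbox{0.95\linewidth}{#1}}\end{center}}

\title{Nearly Tight Asymmetric Streaming Bounds\\ for Approximating Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

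\begin{document}
\maketitle

\begin{abstract}
We study \textit{edit distance} (\ED) in the asymmetric streaming model, where one string can be queried freely and the other is read once. Farhadi, Hajiaghayi, Rubinstein and Seddighin obtained an $O(2^{1/\delta})$ approximation with memory $\tilde O(n^\delta/\delta)$. Later work improved the running time and replaced $n$ by the distance, but the factor remained exponential in $1/\delta$. We give a single-pass deterministic $(1+o(1))$-approximation with memory
\[ n^{O(\log\log\log n/\log\log n)}. \]
We also prove that a deterministic $(1+\epsilon)$-approximation needs memory $n^{\Omega(1/\log\log n)}$ for an absolute constant $\epsilon>0$. Polylogarithmic memory is therefore impossible for deterministic approximation schemes, and our exponent is optimal up to a factor of $O(\log\log\log n)$.

The algorithm uses a nearby substring of the offline string as a first guess for each part of the stream, and corrects the guess from a small sample. The lower bound simulates an interactive proof in which the prover's messages are shifts of periodic strings.
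\end{abstract}

\section{Introduction}

The \textit{edit distance} (\ED) of two strings is the least number of insertions, deletions and substitutions that turn one into the other. If substitutions are forbidden, the distance between two strings of length $n$ becomes $2(n-\LCS)$, where \LCS\ is the length of a \textit{longest common subsequence}. Textbook dynamic programming computes both quantities with linear memory, which is too much when a string is available only as a long stream.

Often one of the two strings is a fixed reference that can be consulted at will. Saks and Seshadhri~\cite{SS13}, following Andoni, Krauthgamer and Onak~\cite{AKO10}, formalized this as the \textit{asymmetric streaming} model. They approximated $n-\LCS$ within $1+\epsilon$ using memory $\tilde O_\epsilon(\sqrt n)$. Farhadi, Hajiaghayi, Rubinstein and Seddighin~\cite{FHRS20} obtained the same bound for \ED. Their main theorem reduces the memory to $\tilde O(n^\delta/\delta)$ at the price of an $O(2^{1/\delta})$ approximation factor. To our knowledge, no fixed constant factor was known with memory $n^\delta$ for all $\delta>0$, and no approximation scheme was known with memory $n^{1/2-\Omega(1)}$.

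In this work, we show that this tradeoff is unnecessary: a single deterministic pass achieves factor $1+o(1)$ with memory $n^{o(1)}$. The natural next goal is polylogarithmic memory, and we prove that it cannot be reached deterministically. For every sufficiently small constant $\epsilon>0$, our two bounds determine the memory of deterministic $(1+\epsilon)$-approximation to be
\[ n^{(\log\log n)^{-1+o(1)}}. \]
Both bounds also hold for $n-\LCS$. In particular, \LCS\ can be approximated within an additive $o(n)$ with memory $n^{o(1)}$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
problem & approximation factor & memory & reference\\ \hline
\ED, $n-\LCS$ & $1+o(1)$ & $n^{O(\log\log\log n/\log\log n)}$ & Theorem~\ref{thm:upper}\\ \hline
\ED, $n-\LCS$ & $1+\epsilon$ & $O_{\epsilon,\delta}(d^\delta(\log n)^{O(1/\delta)})$ & Theorem~\ref{thm:upper}\\ \hline
\ED, $n-\LCS$ & $1+10^{-4}$ & at least $n^{\Omega(1/\log\log n)}$ & Theorem~\ref{thm:lower}\\ \hline
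\ED & $O(2^{1/\delta})$ & $\tilde O(n^\delta/\delta)$ & \cite{FHRS20,CFH21}\\ \hline
\ED & $2^{O(1/\delta)}$ & $(d^\delta/\delta)\polylog n$ & \cite{LZ21}\\ \hline
\ED & $3+\epsilon$ & $\sqrt d\,\polylog n$ & \cite{LZ21}\\ \hline
\ED, $n-\LCS$ & $1+\epsilon$ & $\tilde O_\epsilon(\sqrt n)$ & \cite{FHRS20,CFH21,SS13}\\ \hline
\ED & $1+\epsilon$ & at least $\Omega(1/\epsilon)$ & \cite{LZ21}\\ \hline
\end{tabular}
\caption{New and earlier bounds for deterministic algorithms. Here $d$ is the distance.}
\end{table}

We do not close the $\log\log\log n$ gap in the exponent, and the streaming lower bound does not cover randomized algorithms or large constant factors. Our algorithm takes quasi-polynomial time, whereas those of~\cite{CFH21,LZ21} take polynomial time. The results are asymptotic, and the constants are very large.

\subsection{Related work}

Cheng \textit{et al.}~\cite{CFH21} achieved the tradeoff of~\cite{FHRS20} in polynomial time. Li and Zheng~\cite{LZ21} made the memory depend on the distance and proved the lower bound in the table. A \emph{multiplicative} $(1-\epsilon)$-approximation of \LCS\ is a harder problem: it needs deterministic memory $\Omega(\sqrt n)$ by the bounds of G\'al and Gopalan~\cite{GG10} and Erg\"un and Jowhari~\cite{EJ08}.

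Two recent papers give fast approximation schemes when both strings are stored. Mao and Rubinstein~\cite{MR26} observed that an optimal alignment is nearly straight at most scales, which makes sampling possible, and obtained time $n^2/2^{\log^{\Omega(1)}n}$. A preprint of OpenAI~\cite{OAI26a} obtains randomized time $n^{1+o(1)}$. Section~\ref{sec:product} takes its architecture from that preprint: tables on a tree that decrease over rounds, narrow bands of alignments, a telescoping bound on the nodes where the bands fail, entropy-regularized prediction in the style of Rakhlin and Sridharan~\cite{RS13}, and counting recursive calls by how often they lower an index. Those results concern running time with access to both strings. We need a short description of one string that answers all queries after the string is gone. We prove the required statement from scratch and use no theorem of~\cite{MR26,OAI26a}.

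For constant-factor approximation of \ED, the communication lower bounds we know of are $\Omega(\log n/\log\log n)$~\cite{AK10,AJP10}. Andoni \textit{et al.}~\cite{AKO10} proved an $n^{\Omega(1/\log\log n)}$ bound on the number of \emph{queries} to one string, which does not constrain an algorithm that reads the whole stream. Recursive shifts appear in~\cite{AK10,AKO10}, and rows of tagged cells appear in the $\ell_1$ distortion bound of~\cite{OAI26b}. Chen \textit{et al.}~\cite{CGLRR19} used interactive proofs in fine-grained reductions involving \LCS.

\subsection{Preliminaries}

The \textit{offline} string $\of$ and the \textit{online} string $\on$ both have length $n$, and a character occupies $O(\log n)$ bits. Memory is measured in bits and does not include $\of$. An $\alpha$-approximation of a value $d$ is a number in $[d,\alpha d]$. Logarithms are binary, $\ln$ is the natural logarithm, and $\|x\|$ is the $\ell_1$ norm. We write $\on(a,b]$ for the characters $a+1,\ldots,b$ of $\on$.

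\paragraph{Tables.} Extend $\of$ infinitely in both directions with a new character. For a string $u$ and integers $i,j$, let
\[ D_u(i,j)=\ed(u,\of(i,j]) \ \text{ if } i\le j,\qquad D_u(i,j)=|u|+i-j\ \text{ if } i\ge j. \]
A \textit{state} is a pair $x=(p,q)\in\Z^2$. A \textit{table} is a $1$-Lipschitz function $X:\Z^2\to\Z$ with $X(p,q)\ge|p-q|$. The \textit{product}
\[ (X\otimes Y)(p,q)=\min_{c\in\Z}\ X(p,c)+Y(c,q) \]
is a table. This operation is associative and monotone, and its identity is $|p-q|$. The \textit{true table} of a block $(a,b]$ of the online string is
\[ F_{(a,b]}(p,q)=D_{\on(a,b]}(a+p,\,b+q). \]
A state is \textit{valid} for this block if $0\le a+p\le b+q\le n$. Our goal is to approximate $F_{(0,n]}(0,0)$. The following routine facts are proved in Appendix~\ref{sec:appx}.

\begin{claim}\label{clm:basic}
\textup{(i)} $D_u$ is $1$-Lipschitz, $D_u(i,j)\ge\big||u|-(j-i)\big|$, and $|D_u-D_{u'}|\le\ed(u,u')$.

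\textup{(ii)} $D_{uu'}(i,j)=\min_{c\in\Z}D_u(i,c)+D_{u'}(c,j)$. If $i\le j$, the minimum is attained with $i\le c\le j$.

\textup{(iii)} Suppose all lengths, coordinates and values are polynomial in $n$. Given access to $u$, we can compute $D_u(i,j)$ with $O(\log^2n)$ memory. Given access to polynomially many tables, we can compute an entry of their product with $O(\log^2n)$ extra memory.
\end{claim}

Thus true tables are tables, and the true table of a union of consecutive blocks is the product of theirs. At a valid state this product is attained through valid states.

\subsection{Our Technique: Correcting the Triangle Inequality}

The algorithm of~\cite{FHRS20} replaces a block of $\on$ by a nearby substring of $\of$. This costs a constant factor, and the factors multiply over the levels of the recursion. We use the same substring, but only as a first guess. Suppose it is at distance $k$ from the block. We spread these $k$ edits evenly over the leaves of a tree. The guess then gives the table of every node up to an additive error proportional to the size of that node. The guarantee holds at all states, however small $k$ is compared to the length of the block.

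Next we remove almost all of this error while looking at few nodes. Sampling children directly does not work, because an alignment can bend to exploit the sample. We first define an exact recursion whose value is close to the true one and in which each step chooses among only polylogarithmically many \emph{averages} of the current child values. We then estimate this recursion from coarse estimates at all children and finer estimates at a few, as in multilevel Monte Carlo~\cite{Gil08}. The few nodes consulted form a summary of the block. The random seed is short and its success can be checked, so we find a good seed by enumeration. Summaries can be merged, and the merge-and-reduce scheme~\cite{BS80} gives the streaming algorithm.

\begin{theorem}\label{thm:upper}
There is a single-pass deterministic asymmetric streaming algorithm that finds a $\big(1+(\log n)^{-1/50}\big)$-approximation of $d=\ed(\on,\of)$ with memory $n^{O(\log\log\log n/\log\log n)}$. For any constants $\epsilon,\delta\in(0,1)$, there is such an algorithm with factor $1+\epsilon$ and memory $O_{\epsilon,\delta}\big((d+1)^\delta(\log n)^{O(1/\delta)}\big)$, which does not need to know $d$. Both take quasi-polynomial time. The same holds for $d=n-\lcs(\on,\of)$.
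\end{theorem}

For the lower bound, we pack $n^{\Omega(1/\log\log n)}$ bits into one string so that each bit can be read from an approximate distance to a fixed test string. Reading a bit amounts to checking a claim about the value of a polynomial. As in the sum-check protocol~\cite{LFKN92}, a short message and a random challenge reduce this claim to a simpler one. An alignment sends the message by choosing a shift, and concatenation averages over the challenges. The difficulty is that all possible messages must be shifts of one string. We give two reductions with this property. One halves the degree and the other shrinks the set of evaluation points.

\begin{theorem}\label{thm:lower}
Over an alphabet of size $n$, every deterministic $P$-pass asymmetric streaming algorithm that finds a $(1+10^{-4})$-approximation of $\ed(\on,\of)$, or of $n-\lcs(\on,\of)$, uses memory at least $n^{\Omega(1/\log\log n)}/P$.
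\end{theorem}

\section{Approximating a Product of Tables}\label{sec:product}

Throughout this section $L$ is a sufficiently large integer, and
\[ M=\lceil L^{1/16}\rceil,\qquad H=\lceil L/\log M\rceil,\qquad T=\lceil H/\sqrt M\rceil. \]
Note that $M^{15}\le H\le L$ and $T\le L$. We solve the following problem.

\boxedtext{\texttt{Guided Product}\smallskip

\textbf{Input:} A complete $M$-ary tree of height $H$ and a number $\omega>0$. A node $v$ of height $h$ has \textit{weight} $w_v=\omega M^h$, a hidden table $Z_v$, and a \textit{guide} table $B_v$ with $Z_v\le B_v\le Z_v+w_v$. At a leaf, $B_v=Z_v$. At a node with children $v_1,\ldots,v_M$, we have $Z_v=Z_{v_1}\otimes\cdots\otimes Z_{v_M}$.\smallskip

\textbf{Output:} An estimate of $Z_\rt$ that consults the guides of few nodes.}

\paragraph{An exact recursion.} We define real-valued functions $V_v^0,\ldots,V_v^T$ on states. Put $V_v^t=B_v$ if $t=0$ or $v$ is a leaf. Now fix an internal node $v$ and write $w=w_v$.

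The \textit{grid} of $v$ consists of the multiples of $\max\{1,\lfloor w/L^2\rfloor\}$. Rounding an integer down to the grid moves it by at most $w/L^2$, and an interval of length $\ell w$ contains at most $2\ell L^2+1$ grid points. For a pair $y=(p,q)$ of grid points, a \textit{chain} for $y$ is a sequence $a=(a_0,\ldots,a_M)$ of grid points with $a_0=p$ and $a_M=q$. Its cost in round $t$ is
\[ f^t(a)=\sum_{i=1}^M V^t_{v_i}(a_{i-1},a_i). \]
The chain is \textit{local} if $|a_i-p|\le L^2w$ for all $i$. It is \textit{straight} if $|a_i-p-\frac iM(q-p)|\le M^{-5}w$ for all $i$.

In round $t\ge1$ we make two estimates at $y$. The first considers many chains but is one round late:
\[ W^t(y)=\min\{f^{t-1}(a): a\text{ is a local chain for }y\}. \]
The second uses the set $\cA$ of straight chains for $y$. Let $\lambda=M^3/w$. For a function $G$ on $\cA$ define
\[ \phi(G)=-\frac1\lambda\ln\Big(\frac1{|\cA|}\sum_{a\in\cA}e^{-\lambda G(a)}\Big). \]
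This function is concave and monotone, and $\phi(G+c)=G_0+c$ for constant $c$, where $G_0=\phi(G)$. Write $G^t=f^0+\cdots+f^t$ and $G^{-1}=0$. Let $\pi_t$ be the distribution on $\cA$ proportional to $\exp(-\lambda(G^{t-1}+f^{t-1}))$, and set
\begin{equation}\label{eq:S}
S^t(y)=\phi(G^{t-1}+f^{t-1})-\phi(G^{t-1})-\E_{\pi_t}f^{t-1}+\E_{\pi_t}f^t .
\end{equation}
An estimate is $\infty$ if it has no chains. Finally, with $y$ ranging over pairs of grid points,
\begin{equation}\label{eq:V}
V^t_v(x)=\min\Big\{B_v(x),\ \min_{\|x-y\|\le w}\big(\min\{W^t(y),S^t(y)\}+2\|x-y\|\big)\Big\}.
\end{equation}
The children's values in the current round enter only through the linear term $\E_{\pi_t}f^t$. This will allow us to sample. We first analyze the recursion itself.

\begin{claim}\label{clm:mono}
Every $V_v^t$ is $2$-Lipschitz, and $Z_v\le V_v^T\le\cdots\le V_v^0=B_v$. Moreover, for every internal node $v$ and every straight chain $a$ for $y$,
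\begin{equation}\label{eq:regret}
\sum_{t=1}^TS^t(y)\le\sum_{t=1}^Tf^t(a)+\frac{18w_v}{M}.
\end{equation}
\end{claim}

\begin{proof}
We use induction on the height; leaves are immediate. Let $v$ be internal and $w=w_v$. By the induction hypothesis, every chain $a$ for $y$ satisfies
\begin{equation}\label{eq:range}
Z_v(y)\le f^T(a)\le\cdots\le f^0(a)\le f^T(a)+w.
\end{equation}
Suppose $\cA$ is nonempty. Two straight chains differ by at most $2M^{-5}w$ in each coordinate. Hence $\max_\cA f^t-\min_\cA f^t\le\Delta$ for every $t$, where $\Delta=8M^{-4}w$. Also $\ln|\cA|\le M\ln(4L^2+1)\le M^2$.

Let $\theta_t=\phi(G^t)-\phi(G^{t-1})$, which lies between $\min_\cA f^t$ and $\max_\cA f^t$. For $t\ge1$ let $\mu_t=\phi(G^{t-1}+f^{t-1})-\phi(G^{t-1})$ and $\delta_t=f^{t-1}-f^t\ge0$. Concavity gives $\mu_t\le\theta_{t-1}$, and the definitions give
\[ S^t(y)=\mu_t-\E_{\pi_t}\delta_t,\qquad \theta_t=\mu_t-\frac1\lambda\ln\E_{\pi_t}e^{\lambda\delta_t}. \]
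By Jensen's inequality,
\begin{equation}\label{eq:sandwich}
\theta_t\le S^t(y)\le\mu_t\le\theta_{t-1}.
\end{equation}
So $S^t(y)$ is non-increasing in $t$ and at least $Z_v(y)$. The same is true of $W^t(y)$ by~\eqref{eq:range}. Since $Z_v$ is $1$-Lipschitz, we obtain $Z_v\le V^t_v\le V^{t-1}_v$. A pair $y$ with $\|x-y\|>w$ would contribute at least
\[ Z_v(y)+2\|x-y\|>Z_v(x)+w\ge B_v(x) \]
to~\eqref{eq:V}. We can therefore drop the restriction on $y$ without changing the minimum, which shows that $V_v^t$ is $2$-Lipschitz.

It remains to prove~\eqref{eq:regret}. The function $\delta'=\delta_t-\min_\cA\delta_t$ takes values in $[0,2\Delta]$, and $2\lambda\Delta=16/M\le1$. Using $e^z\le1+z+z^2$ on $[0,1]$, we get
\begin{align*}
S^t(y)-\theta_t&=\tfrac1\lambda\ln\E_{\pi_t}e^{\lambda\delta'}-\E_{\pi_t}\delta'
\le\lambda\,\E_{\pi_t}(\delta')^2\le2\lambda\Delta\,\E_{\pi_t}\delta_t\\
&=2\lambda\Delta\,(\mu_t-S^t(y))\le2\lambda\Delta\,(\theta_{t-1}-\theta_t). &&\text{By \eqref{eq:sandwich}.}
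\end{align*}
These errors telescope, and $\theta_0-\theta_T\le\Delta+w$ by~\eqref{eq:range}. Furthermore,
\[ \sum_{t=0}^T\theta_t=\phi(G^T)\le G^T(a)+\frac{\ln|\cA|}\lambda,\qquad\theta_0\ge f^0(a)-\Delta. \]
Therefore $\sum_{t=1}^T(S^t(y)-f^t(a))\le\Delta+M^2/\lambda+2\lambda\Delta(\Delta+w)\le18w/M$.
\end{proof}

Over all $T$ rounds together, the late estimate loses at most $w$ at a node and the straight estimate loses $O(w/M)$. We now show that the straight estimate applies at most nodes. This is why $T$ can be much smaller than the height.

\begin{claim}\label{clm:converge}
For every state $x$, we have $V^T_\rt(x)\le Z_\rt(x)+36\,(w_\rt+Z_\rt(x))/\sqrt M$.
\end{claim}

\begin{proof}
If $Z_\rt(x)>Mw_\rt$, this follows from $V^T_\rt\le Z_\rt+w_\rt$. So assume $Z_\rt(x)\le Mw_\rt$. Fix minimizers in all the products defining $Z_\rt(x)$. They give each node a state $x_v=(p_v,q_v)$, with $x_\rt=x$ and $Z_v(x_v)=\sum_iZ_{v_i}(x_{v_i})$. For internal $v$ let
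\[ \rho_v=\frac1T\sum_{t=1}^T\Big(V_v^t(x_v)-\sum_{i=1}^MV^t_{v_i}(x_{v_i})\Big). \]
By monotonicity in $t$ and telescoping over the tree, $V^T_\rt(x)-Z_\rt(x)\le\sum_v\rho_v$.

Let $\tau_v$ be the sum of $|q_u-p_u|$ over the leaves $u$ below $v$. Then $\tau_\rt\le Z_\rt(x)\le Mw_\rt$. Let $\sigma_v=(q_v-p_v)/w_v$, which is the average of the $\sigma_{v_i}$. Call $v$ \textit{wild} if $\tau_v>(L^2-1)w_v$, and \textit{bent} if $|\sigma_{v_i}-\sigma_v|>M^{-5}/2$ for some $i$.

For every internal node, $\rho_v\le w_v$ because $V_v^t\le Z_v+w_v$ and $V^t_{v_i}\ge Z_{v_i}$. If $v$ is not wild, round the endpoints of its children's states down to the grid of $v$. The result is a local chain $a$ for a pair $y$ with $\|x_v-y\|\le2w_v/L^2$, and
\[ 2\|x_v-y\|+f^t(a)\le\sum_iV^t_{v_i}(x_{v_i})+8Mw_v/L^2. \]
Since $W^t(y)\le f^{t-1}(a)$, inequality~\eqref{eq:range} gives
\[ \rho_v\le8Mw_v/L^2+w_v/T. \]
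If $v$ is not bent either, then $a$ deviates from the line between its endpoints by at most $M^{-5}w_v/2+w_v/L^2$. So $a$ is straight, and~\eqref{eq:regret} gives
\[ \rho_v\le8Mw_v/L^2+18w_v/(MT). \]

The wild nodes of one level have total weight at most $2Mw_\rt/L^2$. The total weight of the bent nodes, divided by $w_\rt$, is the expected number of bent nodes on a uniformly random root-to-leaf path. Along this path $\sigma_v$ is a martingale, and $\E|\sigma_v|\le M$ at every level. Thus the expected number of internal nodes with $|\sigma_v|>M^2$ is at most $H/M$.

For the other bent nodes, put $A=M^2+1$ and consider the convex function
\[ \psi(z)=z^2\ \text{ for }|z|\le A,\qquad\psi(z)=2A|z|-A^2\ \text{ for }|z|>A. \]
If $|z|\le M^2$, then $\psi(z')-\psi(z)-\psi'(z)(z'-z)\ge\min\{|z'-z|,1\}^2$. Hence the conditional expectation of $\psi(\sigma)$ increases by at least $M^{-11}/4$ in a step from a bent node with $|\sigma_v|\le M^2$. It does not decrease in any step. Since $0\le\psi(z)\le2A|z|$, the total increase is at most $2AM\le4M^3$. The expected number of bent nodes is therefore at most $16M^{14}+H/M\le17H/M$. Altogether,
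\[ \sum_v\frac{\rho_v}{w_\rt}\le\frac{2HM}{L^2}+\frac{8HM}{L^2}+\frac{17H}{MT}+\frac{18H}{MT}\le\frac{36}{\sqrt M}. \qedhere \]
\end{proof}

\paragraph{Sampling the recursion.} For fixed $v$ and $x$, formula~\eqref{eq:V} involves at most $(4L^2+1)^2$ pairs $y$ and at most $K=L^{13}$ pairs consisting of a child and a state. We call the latter \textit{relevant}. They do not depend on the values of any table. Set
\[ \kappa=1/\log L,\qquad \nu=\lceil2\ln K/\kappa\rceil. \]
By Hoeffding's inequality, the average of $C$ independent samples from a distribution on $[-b,b]$ deviates from its mean by $O(b\sqrt{\nu/C})$ in $L_\nu$ norm. Choose $C=O(\nu/\kappa^2)=O(\log^4L)$ so that this deviation is at most $\kappa b$.

For each height $h=1,\ldots,H$, draw a list $I_h$ of $C$ independent uniform elements of $\{1,\ldots,M\}$. These lists form the \textit{seed}. All nodes of one height use the same list. We define estimates $U_v^{t,j}$ of $V_v^t$, where a larger $j$ means a finer estimate.

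\boxedtext{\textbf{Algorithm 1:} computing $U_v^{t,j}(x)$ at a node $v$ of height $h$.
\begin{enumerate}
\item If $h=0$, $t=0$ or $j=0$, return $B_v(x)$.
\item For each $y$ in~\eqref{eq:V}, compute $W^t(y)$, $\pi_t$ and the first three terms of~\eqref{eq:S}, using $U_{v_i}^{r,j-1}$ in place of $V_{v_i}^r$ for all $r<t$. Call the resulting distribution $\hat\pi$.
\item Write $u_i^j=\E_{a\sim\hat\pi}U^{t,j}_{v_i}(a_{i-1},a_i)$. Replace the last term of~\eqref{eq:S} by
\[ \sum_{i=1}^Mu_i^{j-1}+\frac MC\sum_{i\in I_h}\big(u_i^j-u_i^{j-1}\big), \]
where repeated elements of $I_h$ are counted with multiplicity.
\item Evaluate~\eqref{eq:V} with these values and truncate to $[B_v(x)-w_v,\,B_v(x)]$. Return the result, computed with numerical error at most $\kappa2^{-j}w_v$.
\end{enumerate}}

\begin{theorem}\label{thm:sample}
There is a $J=O(L/\log^2L)$ such that $U=U_\rt^{T,J}$ satisfies
\[ \Pr\big[\,|U(x)-V^T_\rt(x)|>w_\rt/L\,\big]\le1/4\qquad\text{for every state }x. \]
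For each seed, all values of $U$ are determined by the guides of a set of $2^{O(L\log\log L/\log L)}$ nodes. This set depends only on the seed.
\end{theorem}

\begin{proof}
Let $\varepsilon(h,t,j)$ be the supremum of $\|U_v^{t,j}(x)-V_v^t(x)\|_{L_\nu}/w_v$ over states $x$ and nodes $v$ of height $h$. We show by induction on $h$ that
\begin{equation}\label{eq:error}
\varepsilon(h,t,j)\le e^{6\kappa h}\,2^{-j}L^{3t}.
\end{equation}
The left side is $0$ if $h=0$ or $t=0$, and at most $1$ if $j=0$. Otherwise fix $v$ and $x$, and write $w=w_v$. Let
\[ \cE_{r,j}=\frac Mw\max\big|U^{r,j}_{v_i}(x')-V^r_{v_i}(x')\big|,\qquad\cE=\max_{r<t}\cE_{r,j-1}, \]
where the first maximum is over the relevant pairs $(v_i,x')$. Then $\|\cE_{r,j}\|_{L_\nu}\le K^{1/\nu}\varepsilon(h-1,r,j)$.

Consider Step~2 first, keeping the true $f^t$ in the last term of~\eqref{eq:S}. Each $f^r$ with $r<t$ changes by at most $\cE w$, and so does $W^t(y)$. The two values of $\phi$ change by at most $(T+1)\cE w$ each and, more precisely, by at most $(2T+1)\cE w$ together. Perturbing the exponents of a normalized exponential distribution by at most $z$ moves it by at most $2z$ in $\ell_1$. Hence $\|\hat\pi-\pi_t\|\le2M^3(T+1)\cE$. Since $0\le f^{t-1}-f^t\le w$, the total change in $S^t(y)$ is at most
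\[ (2T+2)(1+M^3)\,\cE w\le L^2\cE w. \]

Next, $\sum_iu_i^j$ differs from $\E_{\hat\pi}f^t$ by at most $\cE_{t,j}w$. Condition on $I_1,\ldots,I_{h-1}$. This fixes $\hat\pi$ and all estimates at the children, while $I_h$ remains uniform. The expression in Step~3 has mean $\sum_iu_i^j$, and
\[ M|u_i^j-u_i^{j-1}|\le(\cE_{t,j}+\cE_{t,j-1})w. \]
Its deviation from the mean therefore has conditional $L_\nu$ norm at most $\kappa(\cE_{t,j}+\cE_{t,j-1})w$. Taking the maximum over $y$ costs another factor of at most $K^{1/\nu}$. Truncation cannot increase the error, since $V_v^t(x)$ lies in the truncation interval. As $K^{2/\nu}\le e^\kappa$, we conclude that
\[ \varepsilon(h,t,j)\le e^\kappa\Big[(1+\kappa)\varepsilon(h-1,t,j)+\kappa\,\varepsilon(h-1,t,j-1)+L^2\sum_{r<t}\varepsilon(h-1,r,j-1)\Big]+\kappa2^{-j}. \]
Let $b=e^{6\kappa(h-1)}2^{-j}L^{3t}$. By induction, the bracket is at most $(1+3\kappa+4/L)b\le(1+4\kappa)b$. The whole expression is at most $e^\kappa(1+5\kappa)b\le e^{6\kappa}b$, which proves~\eqref{eq:error}.

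Take $J=\lceil9\kappa H+(3T+1)\log L\rceil+2=O(L/\log^2L)$. Then $\varepsilon(H,T,J)\le1/(4L)$, and Markov's inequality gives the probability bound.

A recursive call to a child outside the current list lowers $j$. A node can thus be consulted only if its path from the root leaves the lists at most $J$ times. There are at most $(H+1)2^HC^HM^J$ such nodes. The logarithm of this number is $O(H\log C+J\log M)=O(L\log\log L/\log L)$.
\end{proof}

Suppose that $L=O(\log n)$, that $\omega$ is a rational number with $O(\log n)$ bits, and that all coordinates and guide values are polynomial in $n$. Then Algorithm~1 needs only $\polylog n$ working memory, apart from evaluating guides. The details are in Appendix~\ref{sec:appx}.

\section{$(1+\epsilon)$-Approximation of ED}\label{sec:stream}

We now turn Theorem~\ref{thm:sample} into a procedure that merges summaries of consecutive blocks.

\begin{definition}
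An \textit{$\alpha$-summary} of a block with true table $F$ is a bit string that specifies the block and a table $X$, such that $X\ge F$ at all states and $X\le\alpha F$ at all valid states. Entries of $X$ are computed from the bit string and $\of$, without access to $\on$.
\end{definition}

For large $m$, put $\eta(m)=1/\lceil(\log m)^{1/40}\rceil$.

\begin{claim}\label{clm:merge}
There is a function $\Gamma(m)=m^{O(\log\log\log m/\log\log m)}$ with the following property. Let $m\le n$ exceed a suitable absolute constant, and let $\alpha\le2$. Given $\alpha$-summaries of $m$ consecutive blocks, each with at most $S\ge\log n$ bits, we can deterministically compute a $(1+\eta(m))\alpha$-summary of their union with at most $\Gamma(m)S\log n$ bits.

Evaluating the new summary takes $\polylog n$ working memory beyond that needed to evaluate an old one. So does computing it, apart from its input, its output, and a list of $O(m\log n)$ bits that is written once.
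\end{claim}

\begin{proof}
Let the blocks be $(b_{i-1},b_i]$, with true tables $F_i$ and summary tables $X_i$. For a range $I$ of indices, let $F_I$ be the product of the $F_i$ with $i\in I$. Write $F=F_{[1,m]}$.

\smallskip\noindent\textit{The first guess.} Find integers $c_0,\ldots,c_m$ with $0\le b_0+c_0\le\cdots\le b_m+c_m\le n$ that minimize
\[ k=\sum_{i=1}^me_i,\qquad\text{where }e_i=X_i(c_{i-1},c_i). \]
By Claim~\ref{clm:basic}(ii),
\begin{equation}\label{eq:k}
k\le\alpha F(x)\le2F(x)\qquad\text{for every valid }x.
\end{equation}
For a range $I=[i,j]$, let $u_I=\of(b_{i-1}+c_{i-1},\,b_j+c_j]$ and $e_I=e_i+\cdots+e_j$. Then $\ed(u_I,\on(b_{i-1},b_j])\le e_I$. Define
\[ P_I(p,q)=D_{u_I}(b_{i-1}+p,\,b_j+q)+e_I. \]
By Claim~\ref{clm:basic}, $P_I$ is a table, it equals $P_{\{i\}}\otimes\cdots\otimes P_{\{j\}}$, and $F_I\le P_I\le F_I+2e_I$. It is specified by $O(\log n)$ bits. If $k=0$, then $P_{[1,m]}=F$ and we are done. Assume $k\ge1$.

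Let $Y_i=\min\{X_i,P_{\{i\}}\}$, and let $Y_I$ be the product of the $Y_i$ with $i\in I$. Then
\begin{equation}\label{eq:Y}
F_I\le Y_I\le P_I\le Y_I+2e_I.
\end{equation}
The table $Z=Y_{[1,m]}$ satisfies $F\le Z\le\alpha F$ at valid states.

\smallskip\noindent\textit{The tree.} Apply Section~\ref{sec:product} with $L=\lceil\log3m\rceil$ and $\omega=3k/M^H\le k/m$. Divide $[0,3k)$ into equal half-open intervals, one for each leaf in order. Each node $v$ then corresponds to an interval of length $w_v$. Divide $[0,3k)$ a second time into consecutive intervals of lengths $2e_i+k/m$, for $i=1,\ldots,m$. Assign $Y_i$ to the leaf containing the left endpoint of the $i$th of these intervals. No leaf receives two tables. Leaves that receive none get the identity table. This defines all $Z_v$, with $Z_\rt=Z$ and $w_\rt=3k$.

If the tables assigned below $v$ are $Y_i,\ldots,Y_j$, let
\[ B_v=P_{[i,j-1]}\otimes Y_j, \]
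omitting the first factor when $i=j$. If there are none, let $B_v$ be the identity. The intervals numbered $i,\ldots,j-1$ lie inside the interval of $v$, so $2e_{[i,j-1]}\le w_v$. By~\eqref{eq:Y} we have $Z_v\le B_v\le Z_v+w_v$, and $B_v=Z_v$ at leaves. Each guide is specified by at most one old summary and $O(\log n)$ further bits.

\smallskip\noindent\textit{The new summary.} Let $\hat U$ be the median of $O(\log n)$ independent copies of the estimate in Theorem~\ref{thm:sample}. There are at most $(n+1)^2$ valid states. By a Chernoff bound and a union bound, some choice of seeds gives $|\hat U-V_\rt^T|\le3k/L$ at all of them. Put $\tilde X=\lfloor\hat U+3k/L\rfloor$. Since $Z$ is integer-valued, Claims~\ref{clm:mono} and~\ref{clm:converge} and inequality~\eqref{eq:k} give, at every valid state,
\begin{equation}\label{eq:test}
Z\le\tilde X\le(1+\eta(m))Z.
\end{equation}
Here we used $3k\le6Z$ and $252/\sqrt M+12/L\le\eta(m)$. The seeds have $\polylog n$ bits in total. We enumerate them and keep the first choice that passes the test~\eqref{eq:test}. The new table is
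\[ X(x)=\min_{y\text{ valid}}\ \tilde X(y)+\|x-y\|. \]
It is $1$-Lipschitz. It is at least $F$ everywhere because $F$ is $1$-Lipschitz, and it is at most $(1+\eta(m))\alpha F$ at valid states.

We store the endpoints of the union, $m$, $k$, the seeds, and the names and guides of the consulted nodes. Theorem~\ref{thm:sample} gives the size bound. The list $c_0,\ldots,c_m$ is found one entry at a time by the divide and conquer of Claim~\ref{clm:basic}(iii), restricted to valid states. The same method evaluates $Z$ and the guides. Since $\tilde X$ is evaluated only at valid states, all coordinates and values stay polynomial in $n$, also when summaries are nested. The bounds on working memory follow.
\end{proof}

\paragraph{The streaming algorithm.} We cut the stream greedily into \textit{phrases}, as in the cross parsing of Ziv and Merhav~\cite{ZM93}. A phrase ends as soon as it ceases to be a substring of $\of$, or when the stream ends. While reading it, we keep one occurrence in $\of$ and search $\of$ again after each character. A phrase is thus a substring of $\of$ followed by at most one character. This description has $O(\log n)$ bits and is a $1$-summary. An optimal alignment spends at least one edit on every phrase except possibly the last, so there are at most $d+1$ phrases.

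\boxedtext{\textbf{Algorithm 2:} approximating \ED, with parameters $h$ and $m_0$.
\begin{enumerate}
\item Set $m\leftarrow m_0$, and create empty buffers for levels $0,\ldots,h-1$.
\item Add the summary of each new phrase to level $0$.
\item Whenever a level holds $m$ summaries, remove them and merge them by Claim~\ref{clm:merge} into one summary of the next level.
\item Whenever a summary of level $h$ is created, set it aside and double $m$.
\item At the end, multiply the tables of all stored summaries in stream order, and return the entry $(0,0)$.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\alpha=(1+\eta(m_0))^h$. Our parameters will ensure $\alpha\le2$. Every stored summary has been through at most $h$ merges, so it is an $\alpha$-summary. The stored blocks partition the stream, so the output is an $\alpha$-approximation by Claim~\ref{clm:basic}(ii).

Let $m$ be the final value of the parameter. Either $m=m_0$, or $(m/2)^h$ phrases have been read. Hence $m\le\max\{m_0,2(d+1)^{1/h}\}$. Taking $\Gamma$ non-decreasing, every summary has $O((\Gamma(m)\log n)^h\log n)$ bits. We store $O(hm+\log n)$ summaries, so the memory is
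\[ h\,m\,(\Gamma(m)\log n)^h\polylog n. \]

For the first statement, take $h=\lfloor\log\log n\rfloor$ and $m_0=\lceil n^{1/h}\rceil$. Then $m=O(m_0)$, and the memory is $n^{O(\log\log\log n/\log\log n)}$. Also $\alpha\le1+2h\eta(m_0)\le1+(\log n)^{-1/50}$ for large $n$. For bounded $n$ we store the stream and answer exactly.

For the second statement, take $h=\lceil2/\delta\rceil$. Let $m_0$ be a constant so large that $\alpha\le1+\epsilon$ and $\Gamma(m)^h\le m$ for all $m\ge m_0$. The memory is $O_{\epsilon,\delta}(m^2(\log n)^{h+O(1)})$, as required.

The algorithm consists of polynomially many halting computations. Each has $\polylog n$ working memory and only reads previously stored data. So the running time is $2^{\polylog n}$.

Finally, Claim~\ref{clm:basic} and the bound on the number of phrases also hold for the distance without substitutions. We used no other property of $\ed$, so the result applies to $2(n-\lcs(\on,\of))$.
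\end{proof}

\section{Lower Bound for ED}\label{sec:lower}

This section is independent of the algorithm. Let $g$ be a sufficiently large integer, $R$ the power of two in $[g^2,2g^2)$, and $p$ a prime with $R^2<p\le2R^2$. Put $\gamma=1/1001$. For $K<p$, consider the following problem.

\boxedtext{\texttt{Evaluation} $\Pi(Y,K,r)$\smallskip

\textbf{Input:} Alice has polynomials $a=(a_y)_{y\in Y}$ over $\F_p$ of degree at most $r$. Bob has a query $q=(y,v,b)$ with $y\in Y$, $v\in\{0,\ldots,K\}$ and $b\in\F_p$.\smallskip

\textbf{Output:} YES if $a_y(v)=b$, and NO otherwise.}

We will reduce instances with a large set $Y$ to instances of constant size, and then translate the reductions into strings.

\begin{definition}
A \textit{shift reduction} from $\Pi$ to $\Pi'$ with $Q$ \textit{challenges} consists of maps $a\mapsto a^{z,c}$ and $q\mapsto q^{z,c}$, indexed by $z\in\F_p$ and by $c$ in a set of size $Q$, such that:
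\begin{itemize}
\item If $(a,q)$ is YES, there is $\sigma\in\F_p$ such that $(a^{z,c},q^{z+\sigma,c})$ is YES for all $z$ and $c$.
\item If $(a,q)$ is NO, then for all $z,z'$ there is at most one $c$ for which $(a^{z,c},q^{z',c})$ is YES.
\end{itemize}
\end{definition}

\begin{claim}\label{clm:reductions}
There are shift reductions

\textup{(i) (halving)} from $\Pi(Y,K,2r)$ to $\Pi(Y,K,r)$ with $p$ challenges, for $r\ge1$;

\textup{(ii) (folding)} from $\Pi(Y,K,1)$ to $\Pi(Y,\lfloor2K/3\rfloor,2)$ with between $K/4$ and $p$ challenges, for $K\ge12$.
\end{claim}

\begin{proof}
(i) Write $a_y(X)=f_y(X)+X^rg_y(X)$, where $f_y$ and $g_y$ have degree at most $r$. For $c\in\F_p$, set
\[ a_y^{z,c}(X)=f_y(X)+c\,g_y(X)+z(c-X^r),\qquad q^{z,c}=\big(y,\ v,\ b+z(c-v^r)\big). \]
In the instance $(a^{z,c},q^{z',c})$, the true value minus Bob's claimed value is
\[ \big(a_y(v)-b\big)+(c-v^r)\big(g_y(v)+z-z'\big). \]
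If $a_y(v)=b$, this vanishes for all $c$ when $z'=z+g_y(v)$. Otherwise it is an affine function of $c$ that is nonzero at $c=v^r$, so it has at most one root.

(ii) Write $a_y(X)=\alpha_yX+\beta_y$. The challenges are the integers $c\in[K/3,2K/3]$. Set
\[ a_y^{z,c}(X)=\alpha_y(X^2-c^2)-2c\beta_y+z,\qquad q^{z,c}=\big(y,\ |v-c|,\ z-2cb\big). \]
The new evaluation point is at most $\lfloor2K/3\rfloor$. The true value minus the claimed value is now
\[ \alpha_yv^2+z-z'-2c\big(a_y(v)-b\big). \]
If $a_y(v)=b$, take $\sigma=\alpha_yv^2$. Otherwise the coefficient of $c$ is nonzero, since $p$ is odd.
\end{proof}

The folding step rests on the same completion of the square as the standard small Kakeya sets over finite fields (see~\cite{SS08}). We next define what it means to represent a problem by strings.

\begin{definition}
An \textit{$(\ell,\zeta,\beta)$-encoding} of $\Pi$ assigns strings $A(a)$ and $B(q)$ of length $\ell$ to the inputs, such that:
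\begin{enumerate}
\item[(E1)] If $(a,q)$ is YES, then $\ed(A(a),B(q))\le(1-\gamma+\zeta)\ell$.
\item[(E2)] If $(a,q)$ is NO, then $\lcs(A',B')\le\beta(|A'|+|B'|)+\ell/p$ for all substrings $A'$ of $A(a)$ and $B'$ of $B(q)$.
\item[(E3)] At most $\gamma\ell$ positions of $B(q)$ hold a character that occurs in some $A(a)$.
\end{enumerate}
\end{definition}

For a singleton $Y$, the problem $\Pi(Y,1000,1)$ has a $(1001,0,0)$-encoding. Number the positions $0,\ldots,1000$. Alice writes the character $(i,a_y(i))$ in position $i$. Bob writes $(v,b)$ in position $v$ and a blank everywhere else.

\begin{claim}\label{clm:lift}
Suppose $\Pi$ has a shift reduction to $\Pi'$ with $Q$ challenges, and $\Pi'$ has an $(\ell,\zeta,\beta)$-encoding. Then $\Pi$ has a $\big(p^2Q\ell,\ \zeta+2/p,\ \beta+1/p+\gamma/Q\big)$-encoding, whose alphabet is $Q$ times larger.
\end{claim}

\begin{proof}
Alice's string is a concatenation of $p^2$ \textit{rows}, indexed by $z=0,\ldots,p^2-1$. Row $z$ consists of $Q$ \textit{cells}, one for each challenge in a fixed order. Cell $c$ holds the encoding of $a^{z\bmod p,\,c}$, with every character tagged by $c$. Bob's string is built in the same way. Property (E3) is inherited.

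For a YES instance, regard $\sigma$ as an integer in $[0,p)$. Align Alice's row $z$ with Bob's row $z+\sigma$, cell by cell. All aligned cells are YES instances. Deleting and inserting the remaining rows costs at most $2pQ\ell$, which is a $2/p$ fraction of the length. This proves (E1).

For a NO instance, fix substrings $A',B'$ and an increasing matching of equal characters between them. Let $\Lambda=|A'|+|B'|$. Group the matched pairs according to the pair of cells that contains them. The pairs of cells used form a sequence that is non-decreasing in both coordinates, so there are at most $\Lambda/\ell+4$ groups. Different groups span disjoint intervals in each string. Because of the tags, the two cells of a group have the same challenge. By (E2) for $\Pi'$, the groups that are NO instances contribute at most
\[ \beta\Lambda+(\Lambda/\ell+4)\,\ell/p \]
matched pairs in total. Similarly, at most $\Lambda/(Q\ell)+4$ pairs of rows are used. Each contains at most one YES pair of cells, which contributes at most $\gamma\ell$ by (E3). The matching therefore has size at most $(\beta+1/p+\gamma/Q)\Lambda+8\ell$. Since $8\ell\le p^2Q\ell/p$, property (E2) follows.
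\end{proof}

\begin{claim}\label{clm:index}
Let $N=R^g$. There are strings $A(S)$ for $S\subseteq\Z_N$ and $B(j)$ for $j\in\Z_N$, of a common length $\ell=2^{O(g\log^2g)}$ and over an alphabet of size at most $\ell$, such that $\lcs(A(S),B(j))\le\gamma\ell$ always, and:

\textup{(i)} if $j\in S$, then $\ed(A(S),B(j))\le(1-0.99\gamma)\ell$;

\textup{(ii)} if $j\notin S$, then $\lcs(A',B')\le0.02\gamma(|A'|+|B'|)+0.01\gamma\ell$ for all substrings $A'$ of $A(S)$ and $B'$ of $B(j)$.
\end{claim}

\begin{proof}
Identify $\Z_N$ with $\{0,\ldots,R-1\}^g$. Testing whether $j\in S$ is a special case of $\Pi(\{0,\ldots,R-1\}^g,0,1)$, with constant polynomials. We remove one coordinate of the index set in each of $g$ phases.

A phase starts from $\Pi(Y\times\{0,\ldots,R-1\},K,1)$ with $K<R$. For each $y\in Y$, Alice interpolates a polynomial $a'_y$ of degree less than $R^2$ with
\[ a'_y(iR+v)=a_{(y,i)}(v)\qquad(0\le i<R,\ 0\le v\le K). \]
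Bob replaces $((y,i),v,b)$ by $(y,iR+v,b)$. This gives an equivalent instance of $\Pi(Y,R^2,R^2)$, so an encoding of that problem also encodes ours. We apply $2\log R$ halvings to reach $\Pi(Y,R^2,1)$. Then, as long as the current $K$ is at least $R$, we apply one folding and one halving. The phase ends at $\Pi(Y,K,1)$ with $K<R$.

After the last phase, $Y$ is a singleton. We continue to alternate folding and halving while $K>1000$. The resulting problem is a special case of $\Pi(Y,1000,1)$, which we have already encoded.

The total number of shift reductions is $D=O(g\log R)$. In each run of foldings, $K$ shrinks by a factor of at least $3/2$ per step. Summing over all reductions,
\[ \sum\frac1Q\le\frac Dp+\frac{12g}R+\frac{12}{1000}=0.012+o(1). \]
Apply Claim~\ref{clm:lift} to the reductions in reverse order. For large $g$ we obtain
\[ \zeta=2D/p\le0.01\gamma,\qquad\beta\le D/p+(0.012+o(1))\gamma\le0.02\gamma, \]
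and $\ell\le1001\,p^{3D}=2^{O(g\log^2g)}$. Also $1/p\le0.01\gamma$. The initial alphabet has $1001p+1$ characters, and each reduction multiplies the length by $p^2$ times the factor for the alphabet. So the final alphabet has size at most $\ell$.
\end{proof}

For a given $n$, we can choose $g=\Theta(\log n/(\log\log n)^2)$ so that $(100/\gamma)N\ell\le n$. Then
\begin{equation}\label{eq:N}
N=2^{\Theta(g\log g)}=n^{\Omega(1/\log\log n)}.
\end{equation}
Appending the same suffix to two strings changes neither their edit distance nor their length minus their \LCS. We may therefore pad our instances to length exactly $n$. For strings of equal length $\ell$ we have $\ed\ge\ell-\lcs$. This already gives a bound for randomized communication.

\begin{corollary}
Suppose Alice and Bob each hold a string of length $n$ over an alphabet of size $n$. Any randomized one-way protocol that finds a $(1+10^{-4})$-approximation of their edit distance with probability $2/3$ sends $n^{\Omega(1/\log\log n)}$ bits.
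\end{corollary}

\begin{proof}
The distance between $A(S)$ and $B(j)$ is at most $(1-0.99\gamma)\ell$ if $j\in S$, and at least $(1-0.05\gamma)\ell$ otherwise. So the protocol decides whether $j\in S$. This is the index problem, whose randomized one-way complexity is $\Omega(N)$~\cite{KNR99}.
\end{proof}

In the streaming model the offline string is known in advance, so it must contain all of Bob's queries. We combine many copies of the construction in the manner of~\cite{GG10,EJ08}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $C=100/\gamma$ and $m=CN$. Reading the arguments of $B$ and the elements of the sets modulo $N$, put
\[ \of=B(1)B(2)\cdots B(m),\qquad\on=A(S_1)A(S_2)\cdots A(S_m). \]
Call a pair $(i,j)$ a \textit{hit} if $j\in S_i$.

Call an input \textit{aligned} if, for some $0\le j<N$, at least $m/2$ of the pairs $(i,i+j)$ are hits. Aligning block $i$ of $\on$ with block $i+j$ of $\of$ then gives
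\begin{equation}\label{eq:yes}
m\ell-\lcs(\on,\of)\le\ed(\on,\of)\le2N\ell+m\ell-(m/2-N)\,0.99\gamma\ell\le(1-0.46\gamma)m\ell.
\end{equation}

Call an input \textit{sparse} if every monotone lattice path from $(1,1)$ to $(m,m)$ contains at most $m/10$ hits. As in Claim~\ref{clm:lift}, the pairs of blocks used by a common subsequence lie on one such path, and their groups of matches span disjoint intervals. For a sparse input, Claim~\ref{clm:index} gives
\[ \lcs(\on,\of)\le0.02\gamma\cdot2m\ell+2m\cdot0.01\gamma\ell+(m/10)\gamma\ell=0.16\gamma m\ell, \]
and hence
\begin{equation}\label{eq:no}
\ed(\on,\of)\ge m\ell-\lcs(\on,\of)\ge(1-0.16\gamma)m\ell.
\end{equation}
The ratio between~\eqref{eq:no} and~\eqref{eq:yes} exceeds $1+0.3\gamma>1+10^{-4}$. So the algorithm cannot give the same answer on a sparse input and an aligned input.

Put each element in each $S_i$ independently with probability $\rho=2^{-50C}$. There are at most $4^m$ lattice paths, each with fewer than $2m$ points. Each random bit governs at most $C$ points of a path. An input that is not sparse thus has a path on which at least $m/(10C)$ distinct bits equal $1$. The probability of this is at most $4^m\cdot4^m\cdot\rho^{m/(10C)}\le1/2$.

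Suppose the algorithm uses $\mu$ bits of memory and $P\mu+1\le\rho N/2$. Record its memory after each block in each pass, counting the padding as part of the last block. There are at most $2^{P\mu m}$ possible records. The inputs with a given record form a product set $\mathcal S_1\times\cdots\times\mathcal S_m$, and they all receive the same answer. Some such set contains a sparse input and has probability at least $2^{-P\mu m-1}$.

Let $U_i$ be the union of the sets in $\mathcal S_i$. The probability of the product set is at most $\prod_i(1-\rho)^{N-|U_i|}$, so
\[ \sum_{i=1}^m(N-|U_i|)\le\frac{P\mu m+1}\rho\le\frac{Nm}2. \]
By averaging, there is $0\le j<N$ with $i+j\in U_i$ for at least $m/2$ indices $i$. For each of these indices, choose $S_i\in\mathcal S_i$ containing $i+j$, and choose the other $S_i\in\mathcal S_i$ arbitrarily. This gives an aligned input in the same product set, a contradiction. Therefore $P\mu=\Omega(N)$, and~\eqref{eq:N} proves the theorem.
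\end{proof}

\appendix
\section{Omitted proofs}\label{sec:appx}

\begin{proof}[Proof of Claim~\ref{clm:basic}]
(i) The two formulas for $D_u$ agree when $i=j$. A unit change of $i$ or $j$ stays in one of the regions $i\le j$ and $i\ge j$, and changes the value by at most $1$. For $i\le j$, the other two assertions are the length bound and the triangle inequality for $\ed$. For $i>j$, they follow from the formula and $\big||u|-|u'|\big|\le\ed(u,u')$.

(ii) If $i>j$, then by (i) every $c$ gives a sum of at least $|u|+|u'|+i-j$, and $c=i$ attains this. If $i\le j$, the minimum over $i\le c\le j$ equals $D_{uu'}(i,j)$, since alignments can be cut and concatenated. For $c>j$ we have
\[ D_{u'}(c,j)=D_{u'}(j,j)+(c-j),\qquad D_u(i,c)\ge D_u(i,j)-(c-j), \]
so $c$ is no better than $j$. The case $c<i$ is symmetric.

(iii) We use Savitch's divide and conquer~\cite{Sav70}, which~\cite{FHRS20} also applies to edit distance. To evaluate a product, split the factors in half, try every middle coordinate, and recurse. Every table dominates $|p-q|$, so an optimal middle coordinate differs from the first coordinate by at most the value of the product. It thus lies in a polynomial range. The recursion has depth $O(\log n)$ and stores $O(\log n)$ bits per level. By (ii), the same method reduces $D_u$ to the case of a single character, which a scan of $\of$ solves.

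All three proofs remain valid when substitutions are forbidden.
\end{proof}

\paragraph{Working memory of Algorithm 1.} The recursion has depth at most $H$. One call stores at most $K(T+2)$ child estimates and enumerates chains one at a time, each with $M+1$ coordinates. This is $\polylog n$ numbers in total. Truncation keeps every estimate polynomially bounded. The coordinates at a child differ from those at its parent by at most a polynomial amount, or lie within that amount of the interval between them, so they also stay polynomially bounded.

The only non-rational operations occur in $\phi$ and $\hat\pi$. Before exponentiating, we subtract the smallest cost from all costs. Every exponential then lies in $(0,1]$, their sum is at least $1$, and there are at most $e^{M^2}\le2^L=n^{O(1)}$ terms. The permitted error $\kappa2^{-j}w_v$ is at least $n^{-O(1)}$. It therefore suffices to compute each exponential and logarithm with inverse-polynomial absolute error, which takes $\polylog n$ memory.

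\end{document}
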